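\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\gp}[1]{{\left\langle #1 \right\rangle}}
\def\MZ{{\mathbb{Z}}}
\def\CT{{\mathcal T}}
\def\CN{{\mathcal N}}
\def\CS{{\mathcal S}}

\title[The Finiteness Problem for contracting groups]{The Finiteness Problem for contracting self-similar groups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\maketitle

\begin{abstract}
We prove that no algorithm decides whether a contracting self-similar group, given by an automaton that contains its nucleus, is finite. This answers a question of Bartholdi. Finite presentability, polynomial growth, and zero-dimensionality of the limit space are also undecidable for these groups.
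\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns what can be computed from the finite description of a contracting self-similar group. Such a group acts on a regular rooted tree and is generated by a finite automaton, and the sections of a long element on deep subtrees are shorter than the element by a definite factor. The Grigorchuk group $\Gamma$ \cite{Grig80} is the best known example. Iterated monodromy groups of post-critically finite rational maps supply many others \cite{Nek}.

Contraction is the main source of algorithms in this subject. It solves the Word Problem in polynomial time in every finitely generated contracting group \cite{Nek}. Lysenok, Myasnikov and Ushakov \cite{LMU} used it to solve the Conjugacy Problem in $\Gamma$ in polynomial time, and linear time was reached in \cite{MSU}. In \cite{LMU} the group $\Gamma$ is a test case for an algorithmic theory of groups that have a self-similar description in place of a finite presentation, and other contracting groups are proposed as the next step. For finite presentations, the Adian--Rabin theorem rules out recognizing even finiteness. One may hope that contraction removes this obstacle.

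The Finiteness Problem for automaton groups was posed by Grigorchuk, Nekrashevych and Sushchanskii \cite{GNS}. Gillibert \cite{Gil14} used tilings to show that its analogue for semigroups is undecidable. In automaton groups the Conjugacy Problem \cite{SV} and the Order Problem \cite{Gil18,BM} can be undecidable, the latter even under a contraction hypothesis \cite{BM}. Those two problems concern individual elements, whereas finiteness constrains all elements at once. In the positive direction, Bondarenko and W\"achter \cite{BW} decide finiteness for bounded automata, which generate a special class of contracting groups; see also \cite{Bar26}. Bartholdi \cite[Section 5]{Bar17} asked whether there is such an algorithm for all {\em nuclear} automata, that is, for contracting groups given together with their nucleus.

We show that there is none (Theorem \ref{th:main}). From a finite set of tiles we construct a nuclear automaton. Its group is finite if the tiles do not tile the hyperbolic plane, and otherwise it is infinite and has no finite presentation. Hence finiteness, finite presentability and polynomial growth are undecidable for contracting groups, and a fortiori for the automaton groups of \cite{GNS}. It follows that the dimension of the limit space of a contracting group is not computable (Corollary \ref{co:limit}). We also obtain an infinite contracting group in which every eventually periodic ray has a finite orbit (Corollary \ref{co:aperiodic}). By \cite{DFRW} some ray must have an infinite orbit.

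Our automaton simulates itself, an idea that we take from G\'acs \cite{Gacs} and from the tilings of Durand, Romashchenko and Shen \cite{DRS}. We work with a free product $L$ of two elementary abelian $2$-groups, as one does for $\Gamma$, and follow the subgroup of $L$ formed by the sections of a vertex stabilizer. One step down the tree forces this subgroup into an encoded copy of $L$. After that, any two steps either perform one step of the same automaton on the encoded copy or lead to a finite subgroup. A long run therefore has many levels, each half as fast as the one below it. They fit together like the rows of the binary tiling of the hyperbolic plane.

The main difficulty is to reconcile this with contraction. High levels are encoded by very long words that must be kept for a long time, while every step must shorten every long word. We use a dihedral folding that keeps only every $k$-th letter and nevertheless commutes with all the encodings. The reason is that every $k$-th letter of a periodic word spells the same word again, if the period divides $k-1$. The folding can then be inserted after each step without disturbing the simulation.

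The alphabet of our automaton grows with the set of tiles. We do not know whether the result holds on the binary tree.

\section{Preliminaries}

In this section we fix notation, state the three known results on which the main theorem rests, and introduce the group $L$. All actions are on the right. Endomorphisms are composed from right to left.

\subsection{Contracting groups}

Let $A$ be a finite alphabet. The {\em section} $g|_v$ of an automorphism $g$ of the tree $A^\ast$ is defined by $(vv')\cdot g=(v\cdot g)(v'\cdot g|_v)$. An {\em automaton} is a finite set $Q$ of automorphisms, called {\em states}, that contains $1$ and is closed under inverses and sections. It is given by listing the action of each state on $A$ and its sections at the symbols of $A$.

The group $G=\gp{Q}$ is {\em contracting} if some finite set contains $g|_v$ for each $g\in G$ and all sufficiently long $v$. The least such set is the {\em nucleus}. The automaton is {\em nuclear} if $Q$ is such a set. This is the case if every product of two states has all its first level sections in $Q$.

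\begin{theorem}[Nekrashevych \cite{Nek10}]\label{th:nofree}
A contracting group has no non-abelian free subgroups.
\end{theorem}

\subsection{Tile systems}

A {\em tile system} is a finite set $T$ with relations $\mathsf H\subseteq T^2$ and $\mathsf V\subseteq T^3$. A {\em triangle of height $r$} is a family of tiles $t^j_i\in T$, where $0\le j\le r$ and $0\le i<2^j$, such that
$$(t^j_i,t^j_{i+1})\in\mathsf H \quad\mbox{and}\quad (t^j_i,t^{j+1}_{2i},t^{j+1}_{2i+1})\in\mathsf V$$
whenever these tiles are defined. We say that $T$ {\em tiles} if it has triangles of every height.

\begin{theorem}[Kari \cite{Kari}]\label{th:Kari}
No algorithm decides whether a given tile system tiles.
\end{theorem}

Kari states this for Wang tiles on the binary tiling of the hyperbolic plane; see also \cite{ABM}, and \cite{Marg} for another tessellation. Matching of colors defines $\mathsf H$ and $\mathsf V$. By compactness, a tiling of the plane exists if and only if there are triangles of every height.

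\subsection{The group $L$}

From now on a tile system $T$ is fixed. The elements of $\CS=T\sqcup T^2$ are called {\em stages}. Let $W$ be the elementary abelian $2$-group with basis
$$s,\quad p,\quad a_q,\ b_q,\ c_q\qquad (q\in\CS\cup\{\ast\}),$$
and let $P\le W$ be spanned by the basis elements other than $s$. An element of $W$ is {\em odd} if it is a product of an odd number of basis elements, and {\em even} otherwise. Take two copies $W_0,W_1$ of $W$ and put
$$L=W_0\ast W_1 .$$
We write $P_i,s_i,p_i$ for the copies of $P,s,p$ in $W_i$. A nontrivial element of $W_i$ is a {\em letter of color $i$}, and $|g|$ is the number of letters in the normal form of $g\in L$. We write $H\sim K$ if the subgroups $H,K$ are conjugate in $L$. A subgroup is {\em thin} if it lies in $\gp{W_0,s_1}$ or in $\gp{s_0,W_1}$.

A {\em connector} is a word $u=u_1\cdots u_{2n}$ in odd letters whose colors are $1,0,\ldots,1,0$. Its {\em degree} is $2n+1$. It defines an injective endomorphism $\sigma_u$ of $L$ by
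$$\sigma_u(w)=w\quad (w\in W_0),\qquad \sigma_u(w)=uwu^{-1}\quad (w\in W_1).$$
We have $\sigma_u\sigma_v=\sigma_{\sigma_u(v)u}$. The word $\sigma_u(v)u$ is again a connector, and degrees multiply. A connector is {\em passive} if its letters lie in $P_0\cup P_1$ and, for each color, the product of its letters of that color is trivial. If $u$ and $v$ are passive, then so is $\sigma_u(v)u$.

For $q\in\CS\cup\{\ast\}$ let $\tau_q$ be the passive connector with $8$ letters whose letters of each color are, in order, the copies of $a_q$, $b_q$, $c_q$, $a_qb_qc_q$. Put
$$\rho=p_1p_0p_1p_0,\qquad f=s_1s_0\,\tau_\ast\, s_1s_0s_1s_0,\qquad \kappa=\sigma_\rho .$$
Each stage $q$ has two {\em encodings}:
\begin{equation}\label{eq:encodings}
E_q=\kappa\,\sigma_{\tau_q},\qquad
B_q=\left\{
\begin{array}{ll}
\sigma_f, & \mbox{if } q\in T;\\
\sigma_{\tau_t}\,\kappa, & \mbox{if } q=(t,t')\in T^2.
\end{array}\right.
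\end{equation}
Each of $\kappa,E_q,B_q$ has the form $\sigma_u$ with $u$ of degree $5$, $15$ or $45$.

The connector $e_q$ of $E_q$ has $44$ letters. Its letter in place $5j$ is the $j$-th letter of $\tau_q$, and we call these letters {\em marked}. All its other letters are $p_0$ or $p_1$. A marked letter determines both $q$ and its own place in $e_q$.

\subsection{Separating the encodings}

Let $\bar L=P_0\ast P_1$, the retract of $L$ obtained by killing $s_0$ and $s_1$. The retraction maps $E_q(L)$ onto $H_q=\gp{P_0,e_qP_1e_q^{-1}}$. Prefixes of a word may be empty or equal to the whole word.

\begin{lemma}\label{le:rigid}
Let $q,q'$ be stages and let $\alpha,\beta$ be prefixes of $e_{q'}$. If $e_q\in H_q\alpha^{-1}H_{q'}\beta$, then $q'=q$ and $\alpha\in H_q$.
\end{lemma}

\begin{proof}
We use the Bass--Serre tree of $\bar L$. Its edges are the elements $g\in\bar L$, and $g$ joins the vertices $gP_0$ and $gP_1$. A path with edges $g,gw_1,gw_1w_2,\ldots$ has {\em label} $w_1w_2\cdots$. The prefixes of $e_q$ form a path $I_q$ of $45$ edges from $P_0$ to $e_qP_1$. The subtree $\CT_q=H_qI_q$ is the Bass--Serre tree of $H_q\simeq P_0\ast P_1$ with each edge divided into $45$ parts. We call the ends of the paths $hI_q$, $h\in H_q$, its {\em nodes}.

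Write $e_q=h\alpha^{-1}h'\beta$ with $h\in H_q$ and $h'\in H_{q'}$. The subtree $h\alpha^{-1}\CT_{q'}$ contains the edges $h$ and $e_q$. So it contains the distinct nodes $hP_0$ and $e_qP_1$ of $\CT_q$, and therefore a path $h''I_q$ with $h''\in H_q$. Put $g=\alpha h^{-1}h''$. Then $gI_q$ is a path in $\CT_{q'}$ with label $e_q$.

Suppose that a node of $\CT_{q'}$ is interior to this path. Then $e_q=g_1wg_2$, where $w$ is a letter and $g_1^{-1},g_2$ are prefixes of $e_{q'}$ or of $e_{q'}^{-1}$. One of these two words has at least $22$ letters, so it contains two marked letters. They determine the stage, the position and the direction of reading, so this word can occur in $e_q$ or $e_q^{-1}$ only as a prefix. But it occurs there after the letter $w$, a contradiction.

Hence $gI_q$ is an $H_{q'}$-translate of $I_{q'}$. The two ends of such a path are cosets of different factors, so the first edges and the labels agree. Thus $q'=q$ and $g\in H_q$, which gives $\alpha\in H_q$.
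\end{proof}

\begin{theorem}[Gitik--Rips \cite{GR}, Ribes--Zalesskii \cite{RZ}]\label{th:RZ}
If $H,K$ are finitely generated subgroups of a finitely generated free group, then every double coset $HgK$ is closed in the profinite topology.
\end{theorem}

The same holds in the virtually free group $\bar L$. There such a double coset is a finite union of translates of products of two finitely generated subgroups of a normal free subgroup of finite index.

\begin{lemma}\label{le:action}
For each stage $q$ one can compute a finite transitive $L$-set $X_q$, with points $x_0$ and $x_1=x_0\cdot e_q$, such that the following hold:
\begin{itemize}
\item[1)] $s_0$ and $s_1$ act trivially, $W_0$ fixes $x_0$, and $W_1$ fixes $x_1$.
\item[2)] $x_0\cdot g\neq x_1$ whenever $|g|<44$.
\item[3)] If $\alpha,\beta$ are prefixes of $e_{q'}$ and the points $x_0\cdot\alpha^{-1}$, $x_1\cdot\beta^{-1}$ lie in one orbit of $E_{q'}(L)$, then $q'=q$ and this orbit is $\{x_0\}$.
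\end{itemize}
\end{lemma}

\begin{proof}
By normal forms, every element of $H_qe_q$ has length at least $44$. By Theorem \ref{th:RZ} there is a normal subgroup $N$ of finite index in $\bar L$ with two properties. First, $NH_qe_q$ contains no element of length less than $44$. Second, for each of the finitely many triples $(q',\alpha,\beta)$,
$$e_q\in NH_q\alpha^{-1}H_{q'}\beta\quad\Longrightarrow\quad e_q\in H_q\alpha^{-1}H_{q'}\beta .$$
Let $X_q$ be the set of right cosets of $x_0=NH_q$ in $\bar L$. Then 1) and 2) hold. The hypothesis of 3) says that $e_q\in NH_q\alpha^{-1}H_{q'}\beta$, so 3) follows from Lemma \ref{le:rigid}.

Conditions 1)--3) can be checked for any given finite $L$-set. Hence $X_q$ can be found by search.
\end{proof}

\section{Splittings}

A {\em splitting} of $L$ consists of a finite $L$-set $X$ and {\em sections} $g|_x\in L$, for $g\in L$ and $x\in X$, such that
\begin{equation}\label{eq:cocycle}
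(gh)|_x=g|_x\; h|_{x\cdot g}.
\end{equation}
Since $L$ is a free product, it suffices to define a splitting on $W_0$ and $W_1$ separately. For $H\le L$ put
$$H|_x=\{\,h|_x \mid h\in H,\ x\cdot h=x\,\}.$$
This is a subgroup, and by \eqref{eq:cocycle}
\begin{equation}\label{eq:conj}
(g^{-1}Hg)|_{x\cdot g}\sim H|_x .
\end{equation}
So a subgroup may be replaced by a conjugate if the point is changed accordingly. We do this without comment. In this section we construct three kinds of splittings.

\subsection{Folding}

Let $k=91$, so that $k\equiv1 \pmod{2Z}$ for $Z=5,15,45$. The points of the {\em folding} are the elements of $\MZ/k\MZ$. Odd letters of color $0$ act by $y\mapsto -y$, odd letters of color $1$ act by $y\mapsto 1-y$, and even letters act trivially. A letter $w$ of color $0$ is {\em kept} at $y=0$, and a letter of color $1$ is kept at $y=1/2$. We put $w|_y=w$ if $w$ is kept at $y$, and $w|_y=1$ otherwise.

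Let $g_j$ be the prefix of length $j$ of $s_1s_0s_1s_0\cdots$. The points $0\cdot g_j$, $0\le j<k$, run through $\MZ/k\MZ$ and form a path from $0$ to $1/2$. Each letter fixes a point or moves it to a neighbor in this path.

\begin{lemma}\label{le:fold}
The following hold for the folding:
\begin{itemize}
\item[1)] If $|g|\le k$, then every section of $g$ has length at most $1$.
\item[2)] $L|_0=L$, and if $H$ is thin, then so is $H|_y$.
\item[3)] Let $\sigma$ be one of $\kappa,E_q,B_q$, and let $Z$ be the degree of its connector. Then $\sigma(H)|_{Zy}\sim\sigma(H|_y)$ for all $H\le L$ and all $y$. Every point has the form $Zy$.
\end{itemize}
\end{lemma}

\begin{proof}
Between two kept letters of different colors the point has to cross the whole path, which takes $k-1$ letters. This proves 1). For 2), note that $L|_0$ contains $W_0$ and the section $W_1$ of $g_{k-1}W_1g_{k-1}^{-1}$, and that a section of a letter is that letter or $1$.

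To prove 3), write $\sigma=\sigma_u$ and $Z=2n+1$. The residue $Z$ is invertible modulo $k$. The word $u$ acts by $y\mapsto y-n$, so for odd $w\in W_1$ the element $\sigma(w)$ acts by $y\mapsto Z-y$. Hence $(Zy)\cdot\sigma(g)=Z(y\cdot g)$ for all $g\in L$. By transitivity and \eqref{eq:conj} it suffices to show that
\begin{equation}\label{eq:fold}
\sigma(h)|_0=\sigma(h|_0)\qquad\mbox{whenever } 0\cdot h=0 .
\end{equation}
Both sides are homomorphisms on the stabilizer of $0$. By the Schreier method, this stabilizer is generated by the elements $h=g_jwg_j^{-1}$, where $w$ is a letter that fixes $y=0\cdot g_j$.

In the word $\sigma(h)$, read from $0$, the middle letter $w$ is read at $Zy$ if it has color $0$, and at $Zy-n$ if it has color $1$. We have $Zy=0$ if and only if $y=0$, and $Zy-n=1/2$ if and only if $y=1/2$. So if $w$ is not kept at $y$, both sides of \eqref{eq:fold} are trivial. If $j=0$ and $w\in W_0$, both sides equal $w$.

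There remains the case $j=k-1$, $w\in W_1$. Then $h|_0=w$, and we must check that the section of $\sigma(g_{k-1})u$ at $0$ is $u$. This word consists of the first $kZ-1$ letters of the sequence $(us_1u^{-1}s_0)^\infty$, which has period $2Z$. Its letters are odd and alternate in color. Hence the kept letters are those in places $k,2k,\ldots,(Z-1)k$. Since $ik\equiv i\pmod{2Z}$, they are $u_1,\ldots,u_{Z-1}$.
\end{proof}

\subsection{Decoding}

Fix a stage $q$ and let $u$ be the connector of $B_q$, so that $|u|\le44$. We define a splitting $D_q$ on the set $X_q$ of Lemma \ref{le:action}.

First define auxiliary sections $r(g,x)$ satisfying \eqref{eq:cocycle}. For a letter $w$, put $r(w,x)=w$ if $w\in W_0$ and $x=x_0$, or if $w\in W_1$ and $x=x_1$. Otherwise put $r(w,x)=1$.

Next, let $\delta(x)$ be the least length of an element $g$ with $x_0\cdot g=x$. Let $z(x)$ be the prefix of $u$ of length $\min\{\delta(x),|u|\}$. Then $\delta(x_1)=44$, $z(x_0)=1$ and $z(x_1)=u$. The sections of $D_q$ are
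\begin{equation}\label{eq:decode}
g|_x=z(x)^{-1}\,B_q\big(r(g,x)\big)\,z(x\cdot g).
\end{equation}
In particular $H|_x\sim B_q(r(H,x))$, where $r(H,x)=\{r(h,x)\mid h\in H,\ x\cdot h=x\}$.

\begin{lemma}\label{le:decode}
The following hold for $D_q$:
\begin{itemize}
\item[1)] Sections of elements of $W_i$ lie in $W_i$, and sections of $s_i$ lie in $\gp{s_i}$.
\item[2)] $L|_x$ is conjugate to a subgroup of $B_q(L)$ for every $x$.
\item[3)] $E_q(H)|_{x_0}=B_q(H)$ for every $H\le L$.
\item[4)] $E_{q'}(L)|_x$ is finite unless $q'=q$ and $x=x_0$.
\item[5)] If $H$ is thin, then $\kappa(H)|_x$ is finite for every $x$.
\end{itemize}
\end{lemma}

\begin{proof}
1) Let $w\in W_i$. If $r(w,x)=w$, then \eqref{eq:decode} gives $w|_x=w$. Otherwise $w|_x=z(x)^{-1}z(x\cdot w)$. This is trivial if $\delta(x\cdot w)=\delta(x)$, in particular if $w=s_i$. By symmetry, the only case left is $\delta(x\cdot w)=\delta(x)+1$. Then a shortest word for $x$ followed by $w$ is a shortest word for $x\cdot w$. Such a word alternates in color and starts with color $1$, because $W_0$ fixes $x_0$. The same is true of $u$. So $w|_x$ is trivial or is a letter of $u$ of color $i$.

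2) This is immediate from \eqref{eq:decode}.

3) Since $\delta(x_1)=|e_q|$, each letter of $e_q$ moves the current point when $e_q$ is read from $x_0$. Hence $r(e_q,x_0)=1$. So $E_q(L)$ fixes $x_0$, and $r(E_q(w),x_0)=w$ for every letter $w$.

4) Let $O$ be the orbit of $x$ under $E_{q'}(L)$. When a generator $E_{q'}(w)$ is read from a point of $O$, each of its letters is read at a point of $O\cdot\alpha$ for some prefix $\alpha$ of $e_{q'}$. A nontrivial value of $r$ has color $0$ only at $x_0$, and color $1$ only at $x_1$. If values of both colors occur, then Lemma \ref{le:action}, item 3), gives $q'=q$ and $x=x_0$. Otherwise $r(E_{q'}(L),x)$ lies in $W_0$ or in $W_1$.

5) Consider $K=\kappa(\gp{W_0,s_1})=\gp{W_0,\rho s_1\rho^{-1}}$. The involution $\rho s_1\rho^{-1}$ acts trivially, so the orbits of $K$ are those of $W_0$. The $r$-section of this involution is nontrivial only at the point $x_1\cdot\rho^{-1}$, which differs from $x_0$ since $|\rho|<44$. So $r(K,x_0)=W_0$, and $r(K,x)$ has order at most $2$ for $x\ne x_0$. The group $\kappa(\gp{s_0,W_1})$ is conjugate to $\gp{\rho^{-1}s_0\rho,W_1}$ and is treated in the same way, with $x_0$ and $x_1$ exchanged.
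\end{proof}

\subsection{Relays}

Fix stages $q$ and $q'$. We construct a splitting $R_{q,q'}$ that performs $D_q$ on one kind of encoded subgroup, and performs itself on another kind.

Let $\eta:W\to P$ be the homomorphism that kills $s$, sends $a_\ast,b_\ast,c_\ast$ to $a_{q'},b_{q'},c_{q'}$, and fixes the other basis elements. We apply it to letters without changing their color. It transforms $\tau_\ast$ into $\tau_{q'}$, and it fixes $\rho$ and $\tau_t$ for $t\in T$.

First we define a splitting $R^0$ on $X_q\times\{0,1,\ldots,6\}$. The second coordinate is called the {\em mode}. For each color the modes are partitioned as follows.
$$
\begin{array}{c|c|c|c}
 & \mbox{working mode} & \mbox{open pair} & \mbox{closed pairs}\\ \hline
\mbox{color } 0 & 0 & \{1,2\} & \{3,4\},\ \{5,6\}\\
\mbox{color } 1 & 6 & \{2,3\} & \{0,1\},\ \{4,5\}
\end{array}
$$
Let $w\in W_i$. In the working mode of color $i$, the element $w$ acts on the first coordinate and has its sections from $D_q$. In a pair of color $i$ it leaves the first coordinate alone, and it swaps the two modes if and only if $w\notin P_i$. Its section is $\eta(w)$ in the open pair and $1$ in the closed pairs. By Lemma \ref{le:decode}, item 1), all $R^0$-sections of $W_i$ lie in $W_i$.

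The {\em relay} $R_{q,q'}$ has the same action as $R^0$, and its sections are the images under $\kappa$ of those of $R^0$. Thus sections of letters have length at most $9$.

\begin{lemma}\label{le:relay}
Let $H\le L$. The following hold for $R_{q,q'}$:
\begin{itemize}
\item[1)] $\sigma_f(H)|_{(x,0)}=E_{q'}(H|_x)$, where $H|_x$ is taken in $D_q$.
\item[2)] If $j\neq0$, then $\sigma_f(H)|_{(x,j)}=\kappa(H')$ for a thin subgroup $H'$.
\item[3)] $\big(\sigma_{\tau_t}\kappa(H)\big)|_y\sim E_t(H|_y)$ for every $t\in T$ and every point $y$, where both sides are taken in $R_{q,q'}$.
\end{itemize}
\end{lemma}

\begin{proof}
Throughout the proof, sections at points of $X_q\times\{0,\ldots,6\}$ are those of $R^0$. We begin with an observation. A passive connector $v$ fixes every point, and its section is $\eta(v)$ in mode $2$ and trivial in all other modes. Indeed, the letters of $v$ never change the mode. In a mode other than $2$, the letters of one of the two colors fix the point and have trivial sections, while the letters of the other color multiply to $1$.

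1) From $(x,0)$ the word $s_1s_0$ leads to $(x,2)$. There $\tau_\ast$ has section $\tau_{q'}$, and then $s_1s_0s_1s_0$ leads to $(x,6)$. The letters $s_i$ contribute trivial sections on the way. Hence for every letter $w$, and so for every $w\in L$, the element $\sigma_f(w)$ takes $(x,0)$ to $(x\cdot w,0)$ with section $\sigma_{\tau_{q'}}(w|_x)$. Now apply $\kappa$.

2) On modes, $f$ acts as $(s_1s_0)^3$. It maps
$$\{1,2\}\to\{4,5\},\qquad \{3,4\}\to\{2,3\},\qquad \{5,6\}\to\{0,1\}.$$
So $\sigma_f(L)$ preserves each of the pairs $\{1,2\}$, $\{3,4\}$, $\{5,6\}$. If $f$ is read from a mode $j\ne0$, then $\tau_\ast$ is read outside mode $2$. By Lemma \ref{le:decode}, item 1), the section of $f$ then lies in $\gp{s_0,s_1}$.

Over the pair $\{1,2\}$, the middle letters of $fW_1f^{-1}$ are read in a closed pair. So all sections of $\sigma_f(L)$ lie in $\gp{W_0,s_1}$. Over the other two pairs $W_0$ has trivial sections, so all sections lie in $\gp{s_0,W_1}$. Again apply $\kappa$.

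3) We have $\sigma_{\tau_t}\kappa=\sigma_v$ for a passive connector $v$ with $\eta(v)=v$. Put $h(y)=1$ if $y$ has mode at most $2$, and $h(y)=v$ otherwise. The element $\sigma_v(g)$ acts on points as $g$ does. We claim that
\begin{equation}\label{eq:relay}
\sigma_v(g)|_y=h(y)^{-1}\,\sigma_v(g|_y)\,h(y\cdot g).
\end{equation}
Both sides satisfy \eqref{eq:cocycle}, so we may assume that $g$ is a letter.

Let $g\in W_0$. In modes $0,1,2$ both sides equal $g|_y$, and in the other modes both are trivial. Let $g\in W_1$. In modes $0,1$ both sides are trivial. In the other modes $v|_y=h(y)^{-1}v$, so the left side is $h(y)^{-1}v\,(g|_y)\,v^{-1}h(y\cdot g)$. This is the right side, since $g|_y\in W_1$.

By \eqref{eq:relay} we have $\sigma_v(H)|_y\sim\sigma_v(H|_y)$ in $R^0$. Apply $\kappa$ and use $\kappa\sigma_v=E_t\kappa$.
\end{proof}

\section{The Finiteness Problem for contracting groups}

\subsection{The automaton}

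We make the stages into the vertices of a finite directed graph, whose edges are called {\em moves}. Each move carries a splitting. For a stage $q$, put $\hat q=q$ if $q\in T$, and $\hat q=t'$ if $q=(t,t')$. There are two kinds of moves.
\begin{itemize}
\item A {\em decoding move} is a triple $\mu=(t,t',q)\in T\times T\times\CS$ such that $(t,t')\in\mathsf H$ and, if $q\in T$, also $(q,t,t')\in\mathsf V$. It leads from $t$ to $q'=(t',\hat q)$ and carries the splitting $D_q$. We call $q$ its {\em upper stage}.
\item A {\em relay move} is a pair $(t'',\mu)$, where $t''\in T$ and $\mu$ is a decoding move as above. It leads from $(t'',t)$ to $t''$ and carries the splitting $R_{q,q'}$.
\end{itemize}

The two kinds of moves alternate along every path. A {\em block} is a path consisting of a decoding move $(t,t',q)$ followed by a relay move $(t',\mu)$. Here $\mu$ starts at $\hat q$. The {\em parent} of the block is the move $\mu$ if $q\in T$, and the relay move $(t^+,\mu)$ if $q=(t^+,\hat q)$. In both cases the parent starts at the upper stage $q$. Conversely, given the decoding move $(t,t',q)$, each move starting at $q$ is the parent of exactly one block that begins with $(t,t',q)$.

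The alphabet $A$ has two kinds of symbols:
\begin{itemize}
\item triples $(m,x,y)$, where $m$ is a move, $x$ is a point of its splitting, and $y$ is a point of the folding;
\item pairs $(q,\omega)$, where $q\in\CS$ and $\omega\in W_0\times W_1$.
\end{itemize}
For each stage $q$ we define an action $g\mapsto g^q$ of $L$ on $A^\ast$. If the move $m$ leads from $q$ to $q'$, put
\begin{equation}\label{eq:automaton}
\big((m,x,y)\,v\big)\cdot g^q=\big(m,\ x\cdot g,\ y\cdot(g|_x)\big)\ \Big(v\cdot\big((g|_x)|_y\big)^{q'}\Big).
\end{equation}
Also put $((q,\omega)\,v)\cdot g^q=(q,\omega\bar g)\,v$, where $\bar g$ is the image of $g$ in $W_0\times W_1$. All other words are fixed by $g^q$. Let
$$Q_T=\{\,w^q\mid q\in\CS,\ w\in W_0\cup W_1\,\},\qquad G=\gp{Q_T}.$$
Then $G$ is the direct product of the groups $G_q=\{g^q\mid g\in L\}$, because these have disjoint supports.

If the symbols of a word $v$ spell a path starting at $q$, then iterating \eqref{eq:automaton} gives a {\em formal section} $g|_v\in L$. For other words we put $g|_v=1$. The notation $L|_v$ refers to these formal sections; the stage $q$ will be clear from the context.

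\begin{lemma}\label{le:nuclear}
$Q_T$ is a nuclear automaton and can be computed from $T$. For each $g\in L$, the formal sections $g|_v$ have length at most $1$ for all sufficiently long $v$.
\end{lemma}

\begin{proof}
If $|g|\le2$, then $|(g|_x)|\le18\le k$ for every move. By Lemma \ref{le:fold}, item 1), the element $(g|_x)|_y$ has length at most $1$. So each symbol halves the length of a word, rounding up, and the first level sections of a product of two states are states. Computability follows from Lemma \ref{le:action}.
\end{proof}

\subsection{Live paths}

A {\em schedule} of a path is the sequence of splittings of its moves, with any number of foldings inserted anywhere. An {\em outcome} of $H\le L$ is a group $H|_{x_1}|_{x_2}\cdots$ obtained by choosing a point in each splitting of a schedule. For instance, the groups $L|_v$ are outcomes of $L$.

A path is {\em live} if $L$ has an infinite outcome for some schedule. Subpaths of live paths are live. A path is {\em robust} if, for every schedule, some outcome of $L$ contains an isomorphic copy of $L$.

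\begin{proposition}\label{pr:parents}
Let $\beta_1,\beta_2,\ldots$ be consecutive blocks and $m_1,m_2,\ldots$ their parents. For $n\ge1$ the following hold:
\begin{itemize}
\item[1)] If $\beta_1\cdots\beta_{n+1}$ is live, then $m_1\cdots m_n$ is a path, and it is live.
\item[2)] If $m_1\cdots m_n$ is a robust path, then $\beta_1\cdots\beta_n$ is robust.
\end{itemize}
\end{proposition}

\begin{proof}
Consider a block whose parent $m$ leads from $q$ to $q'$. By \eqref{eq:encodings} and Lemma \ref{le:relay}, its relay move turns $B_q(H)$ into one of the following, up to conjugacy:
\begin{itemize}
\item[(a)] $E_{q'}(H|_x)$, where $x$ is a point of the splitting of $m$;
\item[(b)] $\kappa(H')$, where $H'$ is thin.
\end{itemize}
Moreover, every point $x$ occurs in (a). Here items 1) and 2) of Lemma \ref{le:relay} apply if $q\in T$, and item 3) applies if $q\in T^2$.

1) Fix a schedule for which $L$ has an infinite outcome, and let $q$ be the upper stage in $\beta_1$. After the first decoding move the group is conjugate into $B_q(L)$, by Lemma \ref{le:decode}, item 2). So $B_q(L)$ has an infinite outcome for the rest of the schedule, and we follow this outcome.

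We claim that, up to the end of $\beta_n$, the current group is conjugate to $B_{q}(H)$ or $E_{q}(H)$, according as the last move was a decoding or a relay move. Here $H$ is an outcome of $L$ for a schedule of the parents of the blocks completed so far, and $q$ now denotes the stage that these parents have reached.

A folding preserves this form by Lemma \ref{le:fold}, item 3). A relay move preserves it in case (a). Case (b) cannot occur in $\beta_1,\ldots,\beta_n$. Indeed, foldings keep the group in the form (b) by Lemma \ref{le:fold}, and the next decoding move would make it finite by Lemma \ref{le:decode}, item 5).

Finally, a decoding move is applied to a conjugate of $E_q(H)$. Since the result is infinite, items 3) and 4) of Lemma \ref{le:decode} show that its upper stage is $q$ and that the result is conjugate to $B_q(H)$. In particular, the next parent starts where the previous one ends. This proves the claim. At the end of $\beta_n$ the group $E_q(H)$ is infinite, hence so is $H$.

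2) Fix a schedule of $\beta_1\cdots\beta_n$. Initial foldings can be made to preserve $L$. After the first decoding move we can get a group containing $B_q(L)$, by Lemma \ref{le:decode}, item 3).

In the remaining schedule, delete the decoding moves and replace the relay move of each $\beta_i$ by $m_i$. This gives a schedule of $m_1\cdots m_n$, so it has an outcome $H$ containing a copy of $L$. We can follow the choices that lead to $H$, using (a) for relay moves, Lemma \ref{le:fold}, item 3), for foldings, and the point $x_0$ for decoding moves. The final group contains a conjugate of $E_{q'}(H)\simeq H$, where $q'$ is the end of $m_n$.
\end{proof}

\begin{proposition}\label{pr:finite}
If $T$ has no triangle of height $r$, then no path with $7\cdot2^r$ moves is live, and $G$ is finite.
\end{proposition}

\begin{proof}
A live path with $\ell$ moves contains at least $(\ell-2)/2$ consecutive blocks. By Proposition \ref{pr:parents}, the parents of all but the last of them form a live path with $\ell'$ moves, where $\ell'+4\ge(\ell+4)/2$.

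Suppose that $\pi_r$ is a live path with $7\cdot 2^r$ moves. Applying this step $r$ times we get paths $\pi_{r-1},\ldots,\pi_0$, where $\pi_j$ consists of the parents of consecutive blocks of $\pi_{j+1}$. The path $\pi_0$ has at least $3$ moves, so it contains a block.

Call the initial stage of a block its {\em tile}. The two moves of a block of $\pi_j$ are the parents of two consecutive blocks of $\pi_{j+1}$, which we call its children. If $q$ is the tile of the block, then the first child begins with a decoding move $(t,t',q)$, where $t,t'$ are the tiles of the two children. So $(q,t,t')\in\mathsf V$. The tiles of any two consecutive blocks are related by $\mathsf H$. Hence the descendants of a block of $\pi_0$ give a triangle of height $r$, a contradiction.

Thus $L|_v$ is finite for every stage $q$ and every word $v$ of length $n=7\cdot2^r$. The elements $g\in L$ for which $g^q$ fixes $A^n$ pointwise form a subgroup of finite index. For them, $g^q$ is determined by the sections $g|_v\in L|_v$, $v\in A^n$. So each $G_q$ is finite.
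\end{proof}

\begin{proposition}\label{pr:infinite}
If $T$ tiles, then $G$ is not finitely presentable. In particular, it is infinite.
\end{proposition}

\begin{proof}
We first construct long robust paths. Let $(t^j_i)$ be a triangle of height $r\ge1$. For $1\le j\le r$ we define a robust path $\pi_j$ with $2^{j-1}$ moves, whose decoding moves start at $t^j_0,t^j_1,\ldots$ in this order, the first move being one of them.

Let $\pi_1$ be the single move $(t^1_0,t^1_1,t^0_0)$. It is robust by Lemmas \ref{le:fold} and \ref{le:decode}. Given $\pi_j=m_0m_1\cdots$, let $q_i$ be the initial stage of $m_i$. Then $q_{2i}=t^j_i$ and $q_{2i+1}\in T^2$. Hence $(t^{j+1}_i,t^{j+1}_{i+1},q_i)$ is a decoding move for each $i$. Complete it to the block with parent $m_i$. These blocks form a path $\pi_{j+1}$, which is robust by Proposition \ref{pr:parents}.

It follows that, for some stage $q$, there are arbitrarily long words $v$ such that $L|_v$ contains a copy of $L$. Such a group $L|_v$ contains a non-abelian free group.

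Let $K_n$ be the set of $g\in L$ such that $g^q$ fixes $A^n$ pointwise and $g|_v=1$ for all $v\in A^n$. The $K_n$ form an increasing chain of normal subgroups. Their union is the kernel of $L\to G_q$. Indeed, deep formal sections have length at most $1$ by Lemma \ref{le:nuclear}, and at each stage $q'$ every letter moves the symbols $(q',\omega)$.

Suppose that $G$ is finitely presentable. Then so is its direct factor $G_q$, and therefore $G_q=L/K_n$ for all large $n$. For $v\in A^n$ the formal section is then a well defined homomorphism from the stabilizer of $v$ in $G_q$ onto $L|_v$. Choosing $v$ as above, we see that $G$ contains a non-abelian free group. This contradicts Theorem \ref{th:nofree}.
\end{proof}

\begin{theorem}\label{th:main}
There is no algorithm that, given a nuclear automaton, decides whether it generates a finite group. The same is true with ``finite'' replaced by ``finitely presentable'' or by ``of polynomial growth''. All this remains true for automata in which every first level section of a product of two states is a state.
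\end{theorem}

\begin{proof}
The automaton $Q_T$ is computed from $T$ and has the stated property, by Lemma \ref{le:nuclear} and its proof. If $T$ does not tile, then $G$ is finite by Proposition \ref{pr:finite}, so it has all three properties. If $T$ tiles, then $G$ is not finitely presentable by Proposition \ref{pr:infinite}. Then it has none of them, because by Gromov's theorem a group of polynomial growth is virtually nilpotent and hence finitely presentable. It remains to apply Theorem \ref{th:Kari}.
\end{proof}

The Word Problem is uniformly decidable for automaton groups. So Theorem \ref{th:main} also shows that no computable function of the size of a nuclear automaton bounds the order of its group, when that order is finite.

\subsection{Orbits and limit spaces}

\begin{corollary}\label{co:aperiodic}
There is an infinite contracting automaton group in which every eventually periodic ray of the tree has a finite orbit.
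\end{corollary}

\begin{proof}
Take any $T$ that tiles, for instance one tile with no restrictions. Suppose that an eventually periodic ray has an infinite orbit under $G$. Only one factor $G_q$ moves this ray, and $L|_v$ is infinite for each of its prefixes $v$. So the ray spells an infinite path of moves, all of whose finite subpaths are live. Hence there is a periodic infinite path with this property.

Choose such a path with the least period. The period is even, since the two kinds of moves alternate. By Proposition \ref{pr:parents}, the parents of its blocks form another such path, with half the period. This is a contradiction.
\end{proof}

For the last statement we recall some facts from \cite[Chapter 3]{Nek}. Let $G$ be a contracting group with nucleus $\CN$. Its {\em limit space} $\mathcal J_G$ is the quotient of a locally compact metrizable space $\mathcal X_G$ by a proper action of $G$.

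For each $n$ the space $\mathcal X_G$ has a locally finite cover by compact {\em cells} $C(v,g)$, where $(v,g)\in A^n\times G$, and $C(v,g)\subseteq C(\varepsilon,g)$. The diameters of the cells of level $n$ that meet a fixed compact set tend to $0$ as $n\to\infty$. The group $G$ acts on $A^n\times G$ by $(v,g)\cdot h=(v\cdot h,\,g\,h|_v)$. Two cells of level $n$ meet if and only if an element of $\CN$ takes the index of one to the index of the other.

\begin{corollary}\label{co:limit}
There is no algorithm that, given a nuclear automaton, decides whether the limit space of its group is zero-dimensional. In particular, the topological dimension of the limit space is not computable.
\end{corollary}

\begin{proof}
By Theorem \ref{th:main} it suffices to show that a contracting automaton group $G$ is finite if and only if $\dim\mathcal J_G=0$.

Let $G$ be finite. Then $\mathcal X_G$ is compact, and for every $n$ a connected subset of it is covered by at most $|G|$ cells of level $n$. So this subset is a point. Hence $\mathcal X_G$ and its quotient by $G$ are zero-dimensional.

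Let $G$ be infinite. Then $\gp{\CN}$ is infinite, since a deep level stabilizer of $G$ embeds in a finite direct power of it. Only the identity fixes all the pairs $(v,1)$ with $v\in A^n$, so one of these pairs has an infinite $\gp{\CN}$-orbit. Fix a compact neighborhood $U$ of $C(\varepsilon,1)$. For each $n$ we obtain a chain of cells of level $n$, each meeting the next, that leads from $C(\varepsilon,1)$ to the boundary of $U$. Stop each chain when it first meets this boundary. A Hausdorff limit of these chains is a compact connected set with more than one point. Since $G$-orbits are discrete, the same is true of its image in $\mathcal J_G$. So $\dim\mathcal J_G>0$.
\end{proof}

\end{document}
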